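\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\newcommand{\p}{\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}

\title{\sc Families of analytic geodesic flows on $S^2$ with an integral of any prescribed degree in momenta}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The oldest conservative system on $S^2$ with an integral of fourth degree in momenta comes from Kovalevskaya's top \cite{Kov}. Goryachev \cite{Gor} included it in a family. Selivanova \cite{Se} constructed a further system and a further one-parameter family. She proved that they are smooth, have a quartic integral, have no linear or quadratic one, and differ from the classical cases. Larger families were found by Hadeler and Selivanova \cite{HS} and by Valent \cite{Va4}. For cubic integrals see \cite{Se3,DM,Va3}. All these families depend on finitely many parameters.

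By the {\it least degree} of a system we mean the smallest degree of a polynomial integral that is not a function of the Hamiltonian. Kiyohara \cite{Ki} constructed $C^\infty$ metrics on $S^2$ with an integral of any degree $n\ge3$, and Matveev \cite{Mat} proved that their least degree is $n$. These metrics have constant curvature on an open set, so they are not analytic. There are also spheres of revolution with additional integrals of higher degree \cite{MS,VaZ,DMPS}, but their least degree is one. To our knowledge, no analytic system on $S^2$ of least degree five or more was known, and in degrees three and four no analytic family depending on an arbitrary function was known; compare \cite[\S3.1.1]{BMMT}.

Here we construct, for {\it every} $n\ge3$, a family of {\it real-analytic} metrics on $S^2$ of least degree $n$ which depends on an {\it arbitrary function}. We also determine all their polynomial integrals.

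The parameter lies in the space $\mathcal B$ of bounded odd holomorphic functions on the disc $|s|<4$ that are real for real $s$, with the supremum norm. A function is called {\it holonomic} if it satisfies a nontrivial homogeneous linear differential equation with polynomial coefficients. Our results are the following.

\begin{theo}\label{main1}
For every $n\ge3$ there is $\varepsilon>0$ such that each $\varphi\in\mathcal B$ with $\|\varphi\|<\varepsilon$ defines a real-analytic metric $g_\varphi$ on $S^2$ with these properties. Its curvature is positive and all its geodesics are closed. Its geodesic flow has an integral $F$ which is a homogeneous polynomial of degree $n$ in momenta, has analytic coefficients, and is functionally independent of the Hamiltonian $H$.

If $\varphi$ is not holonomic, then every integral polynomial in momenta is a polynomial in $H$ and $F$ with constant coefficients. In particular, the least degree is $n$.
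\end{theo}

\begin{theo}\label{main2}
Let $n,\varepsilon$ be as above, let $\|\varphi\|,\|\psi\|<\varepsilon$, and let $\varphi$ be not holonomic. If $g_\varphi$ is isometric to a constant multiple of $g_\psi$, then $\psi=\pm\varphi$.

For $n=4$, the metric $g_\varphi$ is not isometric to a multiple of a Maupertuis metric of Kovalevskaya's case or of the systems of \cite{Se}.
\end{theo}

A holonomic function has only finitely many singular points. So one may take
$$\varphi(s)=t\tanh(s/3)+\eta(s),$$
where $t>0$ is small and $\eta\in\mathcal B$ is any small entire function. Different pairs $(t,\eta)$ give different metrics, even up to isometry and scaling.

As in \cite{Ki}, and unlike \cite{Se}, our systems have zero potential. Maupertuis's principle \cite{BKF} lets one insert any potential, but the integral is then obtained on one energy level only. Thus Problem 3.5 of \cite{BMMT}, which asks for least degree five with a nonconstant potential, is not solved here.

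We rely on the description of Zoll metrics by holomorphic discs, due to LeBrun and Mason \cite{LM1,LM2}, in which a metric corresponds to a Lagrangian surface in a complex surface. Our contribution is to choose this surface so that one given polynomial is real on it, and to show that essentially no other polynomial is.

The paper has three more sections. In Section 2 we prove the existence of the discs and read off the metric from their behaviour at the pole. In Section 3 we give a criterion for the existence of a polynomial integral, together with two algebraic lemmas needed to apply it. Section 4 contains the proofs of Theorems \ref{main1} and \ref{main2}.

\section{Existence of the discs and their behaviour at the pole}

Consider the complex sphere and its real part,
$$Z=\{L\in\C^3:\ L_1^2+L_2^2+L_3^2=1\},\qquad N_0=Z\cap\R^3,$$
with the holomorphic area form $\Omega_L(\xi,\xi')=\det(L,\xi,\xi')$. The map
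\begin{equation}\label{Y}
Y(\alpha,\beta)=\frac{\bigl(1-\alpha\beta,\ i(1+\alpha\beta),\ \alpha+\beta\bigr)}{\alpha-\beta}
\end{equation}
identifies $Z$ with the complement of the diagonal in $\C P^1\times\C P^1$. In these coordinates
\begin{equation}\label{Om}
Y(\beta,\alpha)=-Y(\alpha,\beta),\qquad N_0=\{\beta\bar\alpha=-1\},\qquad
\Omega=-2i\,\frac{d\alpha\wedge d\beta}{(\alpha-\beta)^2}.
\end{equation}
A rotation $R\in SO(3)$ acts on $\alpha$ and $\beta$ by one and the same M\"obius map, which we also denote by $R$. Our configuration space is $S^2=\C P^1$, with coordinate $w$. These M\"obius maps are the rotations of the round metric $g_0=4|dw|^2/(1+|w|^2)^2$.

Fix $r>0$ and put $\mathcal U=\{L\in Z:|\mathrm{Im}\,L|<r\}$. Let $\mathcal E$ be the real Banach space of bounded odd holomorphic functions on $\mathcal U$ that are real on $N_0$. The Hamiltonian vector field of $h\in\mathcal E$ is $X_h=L\times\nabla h$. For small $h$, the time-one map $\Phi_h$ of the field $iX_h$ is defined on a fixed neighbourhood of $N_0$. It is holomorphic, has inverse $\Phi_{-h}$, and satisfies
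\begin{equation}\label{Phi}
\Phi_h^*\Omega=\Omega,\qquad \Phi_h(-L)=-\Phi_h(L),\qquad \overline{\Phi_h(L)}=\Phi_{-h}(\bar L).
\end{equation}
Put $N_h=\Phi_h(N_0)$. The restriction of $\Omega$ to this surface is real and nondegenerate. By the identity theorem, a polynomial that vanishes on $N_h$ vanishes on $Z$.

Let $\mathcal A$ be the Sobolev algebra $W^{1,2}$ of complex functions on the circle $|\zeta|=1$. Let $\mathcal A_+$ be the real subspace of functions $u$ that extend holomorphically to the unit disc with $u(0)\in\R$. For $R\in SO(3)$ and small $u\in\mathcal A_+$ put
\begin{equation}\label{disc}
\Lambda_{R,u}(\zeta)=R\,Y\bigl(\zeta e^{u(\zeta)},\,-\zeta e^{u(-\zeta)}\bigr),\qquad 0<|\zeta|\le1 .
\end{equation}
This map is odd in $\zeta$. It is holomorphic in the punctured disc and has a simple pole at $0$.

\begin{prop}\label{exist}
There are $\varepsilon_0,\delta>0$ such that for $\|h\|<\varepsilon_0$ and $R\in SO(3)$ there is exactly one $u\in\mathcal A_+$ with $\|u\|<\delta$ for which $\Lambda_{R,u}$ maps the unit circle into $N_h$. It depends real-analytically on $(h,R)$ and vanishes for $h=0$.
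\end{prop}

\noindent{\em Proof.} Near the equator $\{\beta=-\alpha,\ |\alpha|=1\}$ of $N_0$ define $D=\log(-\beta\bar\alpha)$, using the principal branch. By (\ref{Om}), $D(L)=0$ exactly when $L\in N_0$, and $D(-L)=\overline{D(L)}$. So we have to solve the equation
$$\mathcal G(h,R,u):=D\circ R^{-1}\circ\Phi_{-h}\circ\Lambda_{R,u}=0\qquad\mbox{on } |\zeta|=1 .$$
Since $\Phi_{-h}$ and $\Lambda_{R,u}$ are odd, $\mathcal G$ takes values in
$$\mathcal A_*=\{f\in\mathcal A:\ f(-\zeta)=\overline{f(\zeta)}\}.$$
The map $\mathcal G$ is real-analytic. Indeed, $\Phi_{-h}(L)$ is holomorphic in $L$ and in the complexified variable $h$, superposition with a holomorphic function is an analytic operation in $\mathcal A$, and conjugation is bounded and real-linear.

For $h=0$ we have $\mathcal G(0,R,u)=u(-\zeta)+\overline{u(\zeta)}$. This is a linear isomorphism $\mathcal A_+\to\mathcal A_*$, with inverse
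$$\sum_{k\in\mathbb Z}f_k\zeta^k\ \longmapsto\ \frac{f_0}2+\sum_{k>0}(-1)^kf_k\zeta^k .$$
The analytic implicit function theorem and the compactness of $SO(3)$ finish the proof. \hfill$\Box$

\medbreak
Fix $h$. Denote the solution by $u_R$ and the disc (\ref{disc}) by $\Lambda(R,\zeta)$. Let $R_\theta$ be the rotation $w\mapsto e^{i\theta}w$. Uniqueness gives
\begin{equation}\label{equi}
u_{RR_\theta}(\zeta)=u_R(e^{i\theta}\zeta),\qquad \Lambda(RR_\theta,\zeta)=\Lambda(R,e^{i\theta}\zeta).
\end{equation}
Hence $\sigma=u_R(0)$ depends only on the point $w=R(0)$. It is a real-analytic function of $(h,w)$ and vanishes for $h=0$. We define
$$g_h=e^{-2\sigma}g_0=\lambda\,|dw|^2 .$$
This metric is real-analytic, and its curvature is positive for small $h$.

We write covectors as $p\,dw+\bar p\,d\bar w$. The Hamiltonian of the geodesic flow is then $H=2p\bar p/\lambda$. Let $\Sigma=\{2H=1\}$ be the unit cotangent bundle. For $w\ne\infty$ we have
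$$\alpha(\zeta):=R\bigl(\zeta e^{u_R(\zeta)}\bigr)=w+A\zeta+O(\zeta^2),\qquad A=e^{\sigma}R'(0).$$
Since $|R'(0)|=1+|w|^2$, it follows that $\lambda=4/|A|^2$. Therefore
$$R\longmapsto (w,\ p=i/A)$$
defines an analytic diffeomorphism $SO(3)\to\Sigma$. It is the usual identification for $g_0$, followed by multiplication by $e^{-\sigma}$. Replacing $R$ by $RR_\theta$ multiplies $p$ by $e^{-i\theta}$. From now on we regard $\Lambda=\Lambda(\cdot\,,1)$ as an analytic map $\Sigma\to N_h$.

Every smooth function on $\Sigma$ has a Fourier expansion $f=\sum_{k\in\mathbb Z}f_k\,p^k$ along the fibres, where the $f_k$ are smooth functions of the point $w$. We say that $f$ has {\it order at most} $m$ if $f_k=0$ for all $k>m$.

\begin{theo}\label{geo}
The map $\Lambda:\Sigma\to N_h$ is a surjective submersion and is constant along the orbits of the geodesic flow of $g_h$. All these orbits are closed. Moreover, $\Lambda(w,-p)=-\Lambda(w,p)$ and
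\begin{equation}\label{top}
\Lambda=\nu(w)\,p+(\mbox{terms of order at most }-1),
\end{equation}
where $\nu(w)=\frac1{2i}\bigl(1-w^2,\ i(1+w^2),\ 2w\bigr)$.
\end{theo}

\noindent{\em Proof.} We have $\Lambda(R,\zeta)=Y(\alpha(\zeta),\alpha(-\zeta))$. By (\ref{Y}), its residue at $\zeta=0$ is $\nu(w)p$. By (\ref{equi}), its Laurent coefficient of $\zeta^{-k}$ is a function of $w$ times $p^k$. Together with oddness in $\zeta$, this gives the last assertion.

For fixed $\zeta$, let $\Omega_\zeta$ be the pull-back of $\Omega$ to $SO(3)$ under $\Lambda(\cdot\,,\zeta)$. It is holomorphic in $\zeta$ for $0<|\zeta|<1$, continuous up to the unit circle, and real on that circle. Split $\alpha(\zeta)$ into its even and odd parts,
$$\alpha_+=w+O(\zeta^2),\qquad \alpha_-=A\zeta+O(\zeta^3).$$
By (\ref{Om}), near $\zeta=0$,
$$\Omega_\zeta=i\,\frac{d\alpha_+\wedge d\alpha_-}{\alpha_-^2}
=i\,d\Bigl(\frac{d\alpha_+}{\alpha_-}\Bigr)=\zeta^{-1}d(p\,dw)+O(\zeta).$$
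So $\Omega_\zeta-\zeta^{-1}d(p\,dw)-\zeta\,d(\bar p\,d\bar w)$ is holomorphic in the disc, real on its boundary, and zero at its centre. It therefore vanishes identically. At $\zeta=1$ we get
$$\Lambda^*\Omega=d(p\,dw+\bar p\,d\bar w).$$
The right-hand side is the canonical symplectic form restricted to $\Sigma$. It has rank two, and its kernel is spanned by the geodesic vector field. Since $N_h$ is a surface, $d\Lambda$ has rank two and the same kernel. The image of $\Lambda$ is open and compact, so it is all of $N_h$. The fibres are compact one-dimensional manifolds, so the orbits are closed. \hfill$\Box$

\medbreak
The construction of this section is a local form of that in \cite{LM1}, where the complex surface is $Z/\{\pm1\}\subset\C P^2$. Zoll deformations depending on an odd function were first obtained by Guillemin \cite{Gu}. We gave a direct proof because we need the analyticity of $g_h$ and the expansion (\ref{top}).

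\section{A criterion for polynomial integrals}

\begin{theo}\label{crit}
{\rm (i)} Let $f:\Sigma\to\C$ be smooth, constant along the geodesic flow of $g_h$, and of order at most $m$, where $m\ge0$. Then $f=G\circ\Lambda$ for a complex polynomial $G$ on $\C^3$ of degree at most $m$.

{\rm (ii)} The restrictions to $\Sigma$ of the real integrals that are homogeneous polynomials of degree $m$ in momenta are exactly the functions $G\circ\Lambda$, where $G$ is a complex polynomial such that
$$\deg G\le m,\qquad G(-L)=(-1)^mG(L),\qquad G\mbox{ is real on }N_h .$$
These integrals have analytic coefficients.
\end{theo}

\noindent{\em Proof.} (i) On $\Sigma$ we have $4p\bar p=\lambda$, and Hamilton's equations become
$$\dot w=\frac1{2p},\qquad \dot{\bar w}=\frac{2p}{\lambda},\qquad \dot p=\frac{\p_w\lambda}{2\lambda}.$$
Hence
$$\frac d{dt}(f_kp^k)=\frac2\lambda\,(\p_{\bar w}f_k)\,p^{k+1}
+\frac12\Bigl(\p_wf_k+k f_k\frac{\p_w\lambda}{\lambda}\Bigr)p^{k-1}.$$
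If an invariant function has order at most $k\in\mathbb Z$, its coefficient $f_k$ is therefore holomorphic. In the chart $1/w$ the momentum is $-w^2p$, so $f_k=O(|w|^{2k})$ at infinity. Thus $f_k$ is a polynomial of degree at most $2k$, and $f_k=0$ if $k<0$. In particular, an invariant function of order at most $-1$ is zero.

The components of $\nu$ span the polynomials of degree at most two. So $f_m(w)=G_m(\nu(w))$ for some homogeneous polynomial $G_m$ of degree $m$. By Theorem \ref{geo}, the function $f-G_m\circ\Lambda$ is invariant and has order at most $m-1$. Repeating this step proves (i).

(ii) The restriction of such an integral has order at most $m$, so (i) gives a polynomial $G$. Since $\Lambda$ is odd, we may replace $G$ by its part of parity $(-1)^m$. Since $\Lambda$ is onto, $G$ is real on $N_h$.

Conversely, let $G$ have the three properties. Then $G\circ\Lambda$ is invariant, analytic, real, and of order at most $m$. Being real, it also contains no powers $p^k$ with $k<-m$. By parity, only powers with $k\equiv m \pmod 2$ occur. For $k\ge0$ replace $p^k$ by $p^k(2H)^{(m-k)/2}$, and replace $p^{-k}$ by $(4\bar p/\lambda)^k(2H)^{(m-k)/2}$. This extends $G\circ\Lambda$ to a homogeneous polynomial of degree $m$ in momenta. It is invariant on $\Sigma$, hence everywhere by homogeneity. \hfill$\Box$

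\medbreak
The holomorphy of the top coefficient is classical; see \cite{Kol} and \cite[\S3]{Se}. The view of integrals with one-sided Fourier series as holomorphic functions on a twistor space is developed in \cite{BLP}.

\begin{coro}\label{comm}
Let $P$ be a real homogeneous polynomial of degree $n$ with $X_hP=0$. Then the geodesic flow of $g_h$ has an integral of degree $n$ whose coefficient of $p^n$ is $P(\nu(w))$.
\end{coro}

\noindent{\em Proof.} We have $P\circ\Phi_h=P$, so $P$ is real on $N_h$. Apply Theorem \ref{crit} and (\ref{top}). \hfill$\Box$

\medbreak
The next two lemmas will exclude further integrals.

\begin{lemm}\label{centr}
Let $P$ be a homogeneous polynomial of degree $n$ such that $a(w)=P(\nu(w))$ has a simple zero. If a polynomial $G$ satisfies $X_PG=0$ on $Z$, then it coincides on $Z$ with a polynomial in $P$.
\end{lemm}

\noindent{\em Proof.} We use induction on $m=\deg G$, the case $m=0$ being clear. Let $G_m$ be the top homogeneous part of $G$ and put $b(w)=G_m(\nu(w))$.

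The polynomial $X_PG=\det(L,\nabla P,\nabla G)$ is divisible by $L\cdot L-1$. So its part of degree $n+m-1$, which is $\det(L,\nabla P,\nabla G_m)$, vanishes on the cone $L\cdot L=0$. The curve $\nu$ lies on this cone, and $\nu\times\nu'$ is a nonzero multiple of $\nu$. Using Euler's identity we obtain, at $L=\nu(w)$,
$$0=(\nu\times\nu')\cdot(\nabla P\times\nabla G_m)=n\,a\,b'-m\,a'b .$$
Thus $b^n$ is a constant multiple of $a^m$. As $a$ has a simple zero, either $b=0$, or $n$ divides $m$ and $b=Ca^{m/n}$ with $C$ constant.

After subtracting $CP^{m/n}$ in the second case, we may assume that $b=0$. Then $G_m$ vanishes on the cone and is divisible by $L\cdot L$. So $G$ coincides on $Z$ with a polynomial of lower degree. \hfill$\Box$

\begin{lemm}\label{PF}
Let $\omega(x,c)$ be holomorphic and algebraic in a bidisc centred at the origin, and let $\tau(x,c)=\int_0^x\omega(\xi,c)\,d\xi$. If $y(c)$ is a holomorphic algebraic function whose graph lies in the bidisc, then $\tau(y(c),c)$ is holonomic.
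\end{lemm}

\noindent{\em Proof.} This is the classical Picard--Fuchs argument; see \cite{Man}. Put $\Bbbk=\C(c)$. Choose a nonzero $\Delta\in\Bbbk[x]$ such that $\mathcal O=\Bbbk[x,1/\Delta,\omega]$ is the ring of a smooth affine curve unramified over the $x$-line. The ring $\mathcal O$ is stable under $\p_x$ and $\p_c$. The quotient $\mathcal O/\p_x\mathcal O$ is the first de Rham cohomology of the curve, so it has finite dimension over $\Bbbk$.

The classes of $\omega,\p_c\omega,\p_c^2\omega,\dots$ are therefore linearly dependent. This gives a nonzero operator $\mathcal L=\sum_j a_j(c)\p_c^j$ with polynomial coefficients, and an $f\in\mathcal O$, such that $\mathcal L\omega=\p_xf$. The meromorphic function $f-\mathcal L\tau$ does not depend on $x$. Hence $\mathcal L\tau=f(x,c)-f(0,c)$ is algebraic.

Put $s(c)=\tau(y(c),c)$. By the chain rule, $\mathcal Ls-(\mathcal L\tau)(y(c),c)$ is a polynomial in $c$, in the derivatives of $y$, and in $\omega$ and its derivatives evaluated at $(y(c),c)$. So $\mathcal Ls$ is algebraic. Algebraic functions are holonomic, and hence $s$ is holonomic. \hfill$\Box$

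\section{Analytic metrics on $S^2$}

Fix $n\ge3$ and put
$$Q=L_1^2+2L_2^2+3L_3^2,\qquad P=L_3^{\,n-2}Q,\qquad K=L_3\,Q^{1/(n-2)} .$$
On $N_0$ we have $1\le Q\le3$. Choose $r$ so small that $\mathrm{Re}\,Q>0$ and $|K|<4$ on $\mathcal U$, where the principal root is taken. Then $K$ is holomorphic and odd on $\mathcal U$, whatever the parity of $n$. It is real on $N_0$, and $P=K^{n-2}$. A computation gives
\begin{equation}\label{a}
a(w):=P(\nu(w))=\tfrac14(-iw)^{n-2}(w^4-6w^2+1).
\end{equation}
Regarded as a binary form of degree $2n$, this has six distinct zeros on $S^2$:
\begin{equation}\label{six}
0,\quad \kappa,\quad \kappa^{-1},\quad \infty,\quad -\kappa^{-1},\quad -\kappa,\qquad\mbox{where } \kappa=\sqrt2-1 .
\end{equation}
The four zeros other than $0$ and $\infty$ are simple.

For $\varphi\in\mathcal B$ put $h=\varphi\circ K$. Then $h\in\mathcal E$ and $\|h\|\le\|\varphi\|$. We write $g_\varphi,N_\varphi,\Phi_\varphi$ for $g_h,N_h,\Phi_h$.

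Near the point $(0,1,0)$ of $Z$, the functions $x=L_1$ and $c=K$ are holomorphic coordinates. In them $X_K=\omega^{-1}\p_x$, where $\omega(x,c)$ is algebraic, nowhere zero, and real for real arguments. Define $\tau$ as in Lemma \ref{PF}. Then $(\tau,c)$ are also coordinates, $N_0$ is the set where both are real, and $X_K=\p_\tau$. Since $X_h=\varphi'(K)X_K$, we get
\begin{equation}\label{chart}
\Phi_\varphi(\tau,c)=(\tau+i\varphi'(c),\,c),\qquad
N_\varphi=\{c\in\R,\ \mathrm{Im}\,\tau=\varphi'(c)\}.
\end{equation}
We choose $\varepsilon\le\varepsilon_0$ so small that three conditions hold whenever $\|\varphi\|<\varepsilon$. The curvature of $g_\varphi$ is positive. The formulas (\ref{chart}) are valid in a fixed bidisc in the coordinates $(\tau,c)$. This bidisc contains the points $(\tau,c)$ with $c$ small and $|\tau|\le2|\varphi'(c)|$.

\begin{prop}\label{only}
Let $\|\varphi\|<\varepsilon$ and let $\varphi$ be not holonomic. Every complex polynomial $G$ that is real on $N_\varphi$ coincides on $Z$ with a real polynomial in $P$.
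\end{prop}

\noindent{\em Proof.} Let $G^*$ be the polynomial whose coefficients are conjugate to those of $G$. By (\ref{Phi}), the hypothesis says that $G\circ\Phi_\varphi=G^*\circ\Phi_{-\varphi}$ on $N_0$, and hence on a complex neighbourhood of $N_0$. Evaluate this identity at the point $(\tau,c)=(i\varphi'(c),c)$, and express the result in the coordinates $(x,c)$. We obtain
\begin{equation}\label{y}
G(y(c),c)=G^*(0,c),\qquad\mbox{where } y(c) \mbox{ is defined by }\ \tau(y(c),c)=2i\varphi'(c).
\end{equation}
Here $G(x,c)$ and $\gamma(c)=G^*(0,c)$ are algebraic functions.

Suppose that $\p_xG\not\equiv0$. Then the irreducible polynomial $\rho$ with $\rho(x,c,G(x,c))=0$ involves $x$. The function $\rho(x,c,\gamma(c))$ is not identically zero, since otherwise the minimal polynomial of $\gamma$ would be a proper factor of $\rho$. By (\ref{y}) it vanishes at $x=y(c)$, so $y$ is algebraic. Lemma \ref{PF} and (\ref{y}) now show that $\varphi'$ is holonomic. Then so is $\varphi$, a contradiction.

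Thus $X_KG=0$ in the chart. Since $X_P=(n-2)K^{n-3}X_K$, we have $X_PG=0$ in the chart, and hence on $Z$. By Lemma \ref{centr} and (\ref{a}), $G$ coincides on $Z$ with a polynomial in $P$. Its coefficients are real, because $G$ is real on $N_\varphi$ and the values of $P$ on $N_\varphi$ fill a real interval. \hfill$\Box$

\medbreak
\noindent{\em Proof of Theorem \ref{main1}.} By Section 2 and the choice of $\varepsilon$, the metric $g_\varphi$ is analytic and positively curved, and all its geodesics are closed. Since $X_hP=0$, Corollary \ref{comm} gives a homogeneous integral $F$ of degree $n$ with $F|_\Sigma=P\circ\Lambda$. It is analytic and not constant on $\Sigma$. So $F$ and $H$ are functionally independent on an open dense set.

Now let $\varphi$ be not holonomic, and let $I$ be a polynomial integral. The homogeneous parts of $I$ are integrals, so we may assume that $I$ is homogeneous of degree $m$. By Theorem \ref{crit} and Proposition \ref{only},
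$$I=\sum_k r_kF^k\quad\mbox{on }\Sigma,\qquad r_k\in\R .$$
The function $F^k|_\Sigma$ has order exactly $kn$, with top coefficient $a^k$. Hence $r_k=0$ for $kn>m$. The substitution $p\mapsto-p$ shows that $r_k=0$ unless $kn\equiv m\pmod2$. By homogeneity,
$$I=\sum_kr_kF^k(2H)^{(m-kn)/2},$$
which is a polynomial in $F$ and $H$. If $m<n$, only the term with $k=0$ can occur. \hfill$\Box$

\medbreak
\noindent{\em Proof of Theorem \ref{main2}.} An isometry from $g_\varphi$ to a multiple of $g_\psi$ induces a diffeomorphism $j$ of the unit cotangent bundles. It takes orbits to orbits and commutes with $p\mapsto-p$. Let $\Lambda_\varphi$ and $\Lambda_\psi$ be the maps of Theorem \ref{geo} for the two metrics.

If the isometry preserves orientation, it is holomorphic, and the components of $\Lambda_\psi\circ j$ are odd invariant functions of order at most one. If it reverses orientation, the same is true of $\overline{\Lambda_\psi}\circ j$. By Theorem \ref{crit}(i), the map in question equals $T\Lambda_\varphi$ for a constant complex matrix $T$. Since $\overline{N_\psi}=N_{-\psi}$, we get
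\begin{equation}\label{T}
TN_\varphi=N_{\pm\psi}.
\end{equation}
In particular $TL\cdot TL=1$ on $N_\varphi$, hence on $Z$. So $T\in O(3,\C)$.

By (\ref{T}), $P\circ T$ is real on $N_\varphi$. By Proposition \ref{only}, it is a polynomial in $P$ on $Z$. Composing with $\Lambda_\varphi$ and comparing top coefficients, we see that $P(T\nu(w))$ is a nonzero constant multiple of $a(w)$. The matrix $T$ acts on the conic $w\mapsto[\nu(w)]$ by a M\"obius map, and this map determines $T$ up to sign. We have shown that it permutes the six points (\ref{six}).

These points lie on a circle and are listed in cyclic order. So the M\"obius maps permuting them form a subgroup $\Gamma$ of the dihedral group of order $12$. The group $\Gamma$ contains the four maps $\pm w,\ \pm1/w$, so its order is $4$ or $12$. It does not contain the cyclic shift, because the cross-ratio
$$\frac{(x_2-x_1)(x_4-x_3)}{(x_3-x_1)(x_4-x_2)}$$
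equals $\kappa$ for $(-\kappa,0,\kappa,\kappa^{-1})$ and $\kappa^2$ for $(0,\kappa,\kappa^{-1},\infty)$. Thus $\Gamma=\{\pm w,\pm1/w\}$. These four maps are induced by diagonal matrices with entries $\pm1$, so $T$ is such a matrix.

It follows that $TN_0=N_0$ and $K\circ T=\pm K$. Hence $T\Phi_\varphi T^{-1}=\Phi_{\pm\varphi}$ and $TN_\varphi=N_{\pm\varphi}$. By (\ref{T}) and (\ref{chart}), $\psi'=\pm\varphi'$ on an interval. Both functions are odd and holomorphic, so $\psi=\pm\varphi$.

Finally, let $n=4$. By Theorem \ref{main1}, every homogeneous quartic integral of $g_\varphi$ is a linear combination of $F$ and $H^2$. So its top coefficient either vanishes identically or has exactly six distinct zeros on $S^2$. This property is preserved by isometries and scalings.

The Maupertuis metrics of the systems in \cite{Se} have a quartic integral whose top coefficient is a nonzero multiple of $w^4$, where $w$ is a conformal coordinate with the poles at $0$ and $\infty$ \cite[proof of Proposition 3.5]{Se}. The same holds in Kovalevskaya's case, where the quartic part of the integral can be taken equal to the fourth power of the axial angular momentum modulo the kinetic energy \cite[\S2.1]{Va4}. This coefficient vanishes at the two poles only, so these metrics differ from $g_\varphi$. \hfill$\Box$

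\end{document}
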